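\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Theo}{Theorem}[section]
\newtheorem{lem}[Theo]{Lemma}
\newtheorem{prop}[Theo]{Proposition}
\theoremstyle{definition}
\newtheorem*{nota}{Notation}
\theoremstyle{remark}
\newtheorem*{rema*}{Remarks}
\newtheorem{rema}[Theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[Threshold for the axisymmetric Euler equations]
{On the threshold for global existence for the axisymmetric Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the $3$D axisymmetric Euler equations without swirl are globally well-posed in a Besov space $B^s_{p,q}$ of Lipschitz vector fields if and only if $s\geq\frac43+\frac2p$, with no further assumption on the data. This covers the critical space $B^2_{3,1}$ and all $C^{1,1/3}$ velocities, decaying or not. We also obtain blow-up from a vorticity which is $C^{1/3}$ up to a power of a logarithm.
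\end{abstract}
\maketitle

\section{Introduction}

We consider the Euler system for a perfect incompressible fluid filling $\RR^3$,
$$
\mbox{(E)}\left\lbrace
\begin{array}{l}
\partial_t u+(u\cdot\nabla)u+\nabla \pi=0,\\
\diver u=0,\\
u_{|t=0}=u_0.
\end{array}
\right.
$$
The velocity $u$ will always be bounded, and the pressure is normalized by $\nabla\pi=\nabla(-\Delta)^{-1}\diver\diver(u\otimes u)$. The system is locally well-posed in $B^s_{p,q}$, $p,q\in[1,\infty]$, as soon as this space consists of Lipschitz functions, that is, when
\begin{equation}\label{adm}
s>1+\tfrac3p,\qquad\hbox{or}\qquad s=1+\tfrac3p\ \hbox{ and }\ q=1;
\end{equation}
see Chae \cite{Chae}, Pak and Park \cite{PP}, and \cite[Chapter 7]{BCD}.

In this paper a vector field is called \emph{axisymmetric} if it reads
$$
u=u^r(r,z)e_r+u^z(r,z)e_z,\qquad x=(x_1,x_2,z),\quad r=\sqrt{x_1^2+x_2^2},
$$
so that there is no swirl. Its vorticity is $\omega=\omega^\theta e_\theta$, and for a solution of (E) the quantity $f:=\omega^\theta/r$ obeys
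\begin{equation}\label{transport}
\partial_tf+u\cdot\nabla f=0.
\end{equation}
Ukhovskii and Yudovich \cite{UY}, and later Shirota and Yanagisawa \cite{SY}, deduced from \eqref{transport} global existence in Sobolev spaces. Danchin \cite{Dan} treated bounded vorticities with $\omega_0$ and $f_0$ in the Lorentz space $L^{3,1}$. In the critical spaces $B^{1+3/p}_{p,1}$, Abidi, Hmidi and Keraani \cite{AHK07} proved global existence under two additional hypotheses: a Dini type condition on $\omega_0$, which they removed in \cite{AHK10}, and $f_0\in L^{3,1}$. The latter is automatic for $p<3$, but not for $p\geq3$. More recently Shao, Wei and Zhang \cite{SWZ} obtained global solutions when $u_0\in L^2$, $f_0\in L^{3,\infty}$ and $|\omega_0|\lesssim r^\alpha$ for some $\alpha\in]0,1[$. This includes $u_0\in C^{1,1/3}\cap L^2$.

Some restriction is necessary. Elgindi \cite{Elg} discovered that axisymmetric $C^{1,\alpha}$ solutions may blow up when $\alpha$ is small; see also \cite{CMZ}. Every $\alpha<\frac13$ was reached by Shkoller \cite{Shk}, Chen \cite{Chen} and Shao, Wei, Zhang and Zhang \cite{SWZZ}. Bang and Cheskidov \cite{BC} found a single blow-up datum lying in all these H\"older spaces, and Yang \cite{Yang} proved blow-up in $B^{1+3/p}_{p,1}$ for $p>3$.

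To our knowledge, two questions are left open by these works. The first is the critical space with $p=3$. The second is the role of decay at infinity: the global results above do not apply to general data in $L^p$ with $p\geq3$, nor to general bounded data, however smooth. We answer both.

\begin{nota}
For $b\in\RR$ and $k\in\ZZ$ we set
$$
Q_b=\{r\leq1,\ |z-b|\leq1\},\qquad \cA_k=\{2^{-k-1}<r\leq2^{-k}\}.
$$
The lifespan of the solution is denoted by $T^*$, and $C_0$ stands for constants which depend only on $u_0$.
\end{nota}

Our main result is the following classification.

\begin{Theo}\label{main}
Let $(s,p,q)$ satisfy \eqref{adm}. The following are equivalent.
\begin{itemize}
\item[(i)] For every axisymmetric divergence free $u_0\in B^s_{p,q}$, the solution of {\rm(E)} is global and belongs to $L^\infty_{\rm loc}(\RR_+;B^s_{p,q})$.
\item[(ii)] $s\geq\frac43+\frac2p$.
\end{itemize}
In particular, the axisymmetric Euler equations are globally well-posed in $B^{1+3/p}_{p,1}$ if and only if $p\leq3$.
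\end{Theo}

It follows from two more precise statements.

\begin{Theo}\label{glob}
Let $u_0\in B^1_{\infty,1}$ be axisymmetric and divergence free. Assume that one of the following holds:
\begin{itemize}
\item[(a)] $\sup_b\|f_0\|_{L^{3,1}(Q_b)}<\infty$;
\item[(b)] $\sup_b\sum_{k\geq0}\|f_0\|_{L^{3,\infty}(Q_b\cap\cA_k)}<\infty$;
\item[(c)] $\sup_b\|f_0\|_{L^{3,\infty}(Q_b)}<\infty$, and $|\omega_0|\leq C_0r^\alpha$ for some $\alpha\in]0,1[$.
\end{itemize}
Then {\rm(E)} has a unique global solution $u\in\mathcal C(\RR_+;B^1_{\infty,1})$, and
$$
\forall t\geq0,\qquad\|u(t)\|_{L^\infty}\leq C_0e^{C_0t}.
$$
\end{Theo}

\begin{Theo}\label{blow}
There exist $N>0$ and an axisymmetric divergence free field $u_0\in L^2\cap L^\infty$ for which $T^*\leq1$, and whose vorticity is continuous, supported in $\{|x|\leq2\}$, locally Lipschitz off the axis, and satisfies
\begin{equation}\label{logdata}
|\omega_0|+r|\nabla\omega_0|\leq C\,r^{\frac13}\log^N(4/r),\qquad 0<r\leq2.
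\end{equation}
This field belongs to $B^s_{p,q}$ whenever $p>3$ and $s<\frac43+\frac2p$.
\end{Theo}

\begin{rema*}
i) Case (a) contains the global existence results of \cite{AHK07,AHK10}, and case (c) is the uniformly local version of the three-dimensional result of \cite{SWZ}. Case (b) gives $p=3$. Even for compactly supported vorticities it is implied by neither of the other two; see Remark \ref{example}.

ii) For $p=q=\infty$, Theorem \ref{main} says that every bounded axisymmetric $C^{1,1/3}$ velocity generates a global solution.

iii) The new part of Theorem \ref{main} is (ii)$\Rightarrow$(i). The converse is due to \cite{Yang} on the critical line, and in general it could also be extracted from the explicit rings of \cite{BC}. Theorem \ref{blow} gives an independent proof and a sharper conclusion: for the datum of \cite{BC}, the ratio $|\omega_0|/r^{1/3}$ is not bounded by any power of $\log(1/r)$. We do not determine the best exponent $N$.
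\end{rema*}

The proof of Theorem \ref{glob} rests on two estimates. The first bounds the velocity linearly by the largest displacement of the particles. It combines \eqref{transport} with uniformly local energy estimates, a tool that we take from the two-dimensional works of Zelik \cite{Zel} and Gallay \cite{Gal}. The second bounds $u^r/r$ shell by shell. The point is that the number of shells $\cA_j$ which a given shell can reach is at most linear in $\int_0^t\|u^r/r\|_{L^\infty}$. The Lipschitz bound then follows by the decomposition method of \cite{AHK10}, which goes back to Vishik \cite{Vis}.

For Theorem \ref{blow} we prescribe $f$ on a moving cone which the particles cross, and we recover the initial datum by a fixed point argument. A Schauder scheme with data on a curve transversal to the characteristics was used in \cite{SWZZ} for self-similar profiles; ours is time dependent and involves no profile. The approximation of the velocity by a linear strain follows Kiselev and \v Sver\'ak \cite{KS} and Elgindi \cite{Elg}.

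Section 2 collects the tools. Theorem \ref{glob} is proved in Section 3, and Theorems \ref{blow} and \ref{main} in Section 4.

\section{Notations and preliminaries}

We write $X\lesssim Y$ for $X\leq CY$, and $X\approx Y$ if also $Y\lesssim X$. The operators $\Delta_j$, $j\geq-1$, are the nonhomogeneous Littlewood--Paley blocks, built on radial cut-offs, and $\|v\|_{B^s_{p,q}}=\|(2^{js}\|\Delta_jv\|_{L^p})_j\|_{\ell^q}$. On Lorentz spaces we use H\"older's inequality, real interpolation and invariance under measure preserving maps. We need the following form of the local theory.

\begin{prop}[\cite{Chae,PP}, {\cite[Chapter 7]{BCD}}]\label{local}
Let $(s,p,q)$ satisfy \eqref{adm} and let $u_0\in B^s_{p,q}$ be divergence free. Then {\rm(E)} has a unique maximal solution
$$
u\in L^\infty_{\rm loc}([0,T^*[;B^s_{p,q})\cap\mathcal C([0,T^*[;B^1_{\infty,1}),
$$
which is continuous with values in $B^s_{p,q}$ if $q<\infty$. If $T^*<\infty$, then $\int_0^{T^*}(\|u\|_{L^\infty}+\|\nabla u\|_{L^\infty})dt=\infty$.
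\end{prop}

In particular $T^*$ does not depend on the space in which $u_0$ is placed. Axisymmetry is preserved, by uniqueness. Let $X(t,\cdot)$ be the flow of $u$, which is $C^1$ and preserves the measure, and set
$$
D(t)=1+\int_0^t\|u\|_{L^\infty},\quad L(t)=\int_0^t\|u^r/r\|_{L^\infty},\quad U(t)=\int_0^t\|\nabla u\|_{L^\infty}.
$$
Cauchy's formula for the vorticity reads
\begin{equation}\label{cauchy}
\omega(t,X(t,y))=\nabla X(t,y)\,\omega_0(y)=\frac{r(X(t,y))}{r(y)}\,\omega_0(y),
\end{equation}
and we have
\begin{equation}\label{flow}
|X(t,y)-y|\leq D(t),\qquad e^{-L(t)}\leq\frac{r(X(t,y))}{r(y)}\leq e^{L(t)}.
\end{equation}
If $v$ is axisymmetric, so is $\Delta_jv$. Hence $\Delta_j\omega_0$ is parallel to $e_\theta$ and vanishes on the axis.

We turn to the Biot--Savart law. Given points $x,y$ with coordinates $(r,z)$ and $(r',z')$, define $d,\bar d\geq0$ and $K$ by
$$
d^2=(r-r')^2+(z-z')^2,\qquad \bar d^{\,2}=(r+r')^2+(z-z')^2,
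$$
$$
K(x,y)=\frac{r'^2}{d\,\bar d^{\,3}}\,\mathbf 1_{d<1}.
$$

\begin{lem}\label{kernel}
Let $g$ be a function of $(r,z)$, let $u\in C^1_b$ be axisymmetric and divergence free, and let $\ell>0$. Then
\begin{align}
\int_{B(x,\ell)}\frac{r'|g(y)|}{|x-y|^2}dy&\lesssim(r+\ell)^{\frac35}\ell^{\frac15}\|g\|_{L^{5/2}(\{|z'-z|\leq\ell\})},\label{pot}\\
|u(x)|&\lesssim\ell^{-3}\int_{B(x,\ell)}|u|\,dy+\int_{B(x,\ell)}\frac{|\omega(y)|}{|x-y|^2}dy,\label{locBS}\\
|u^r(x)|/r&\lesssim\|u\|_{L^\infty}+\int K(x,y)|f(y)|dy.\label{ur}
\end{align}
Moreover, uniformly in $x$ and $j\in\ZZ$,
\begin{align}
\int K(x,y)|g(y)|dy&\lesssim\min\big(\|g\|_{L^\infty},\|g\|_{L^{3,1}}\big),\label{K1}\\
\int_{\cA_j}K(x,y)|g(y)|dy&\lesssim\min\big(\|g\|_{L^{3,\infty}},2^{-j}\|g\|_{L^\infty(\cA_j)}\big).\label{K2}
\end{align}
\end{lem}

\begin{proof}
Take $x=(r,0,z)$ and $y=(r'\cos\vartheta,r'\sin\vartheta,z')$, $|\vartheta|\leq\pi$. Then $|x-y|^2=d^2\cos^2\frac\vartheta2+\bar d^{\,2}\sin^2\frac\vartheta2$, so that
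\begin{equation}\label{angle}
\int_{-\pi}^\pi\frac{d\vartheta}{|x-y|^2}=\frac{2\pi}{d\,\bar d},\qquad|x-y|\gtrsim d+\bar d\,|\vartheta|.
\end{equation}
As $r'\leq\bar d$, the left side of \eqref{pot} is at most $2\pi\iint_{d<\ell}r'|g|\,d^{-1}dr'dz'$. H\"older's inequality with exponents $\frac52$ and $\frac53$ gives \eqref{pot}.

Let $G$ be the product of $1/(4\pi|x|)$ with a radial cut-off supported in the unit ball and equal to $1$ near $0$. Then $-\Delta G=\delta_0-\Theta$, with $\Theta$ smooth, radial and supported in the unit ball. Since $-\Delta u=\curl\omega$,
$$
u=\Theta*u+v,\qquad v(x)=\int\nabla G(x-y)\times\omega(y)\,dy.
$$
This proves \eqref{locBS} for $\ell=1$, and the general case follows by scaling.

The field $\Theta*u$ is axisymmetric with gradient $O(\|u\|_{L^\infty})$, which accounts for the first term in \eqref{ur}. Write $\nabla G(x)=\gamma(|x|)x$, where $|\gamma'(\rho)|\lesssim\rho^{-4}\mathbf 1_{\rho<1}$. Then
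$$
v^r(x)=-\iint(z-z')r'^2f(r',z')\Big(\int_{-\pi}^\pi\gamma(|x-y|)\cos\vartheta\,d\vartheta\Big)dr'dz'.
$$
Integrating by parts and using \eqref{angle}, we bound the inner integral by
$$
C\,rr'\,\mathbf 1_{d<1}\int_{-\pi}^\pi\frac{\sin^2\vartheta}{|x-y|^5}d\vartheta\lesssim\frac{rr'}{d^2\,\bar d^{\,3}}\mathbf 1_{d<1}.
$$
Since $|z-z'|\leq d$, we get \eqref{ur}.

We have $\int K\,dy\lesssim\iint_{d<1}d^{-1}dr'dz'\lesssim1$. By \eqref{angle}, $K$ is also dominated by the angular average of $|x-y|^{-2}$, a function of $L^{3/2,\infty}$. This gives \eqref{K1}. Finally, on $\cA_j$ we have $K\lesssim\rho^2d^{-1}(d+\rho)^{-3}$ with $\rho=2^{-j}$. Hence $\|K(x,\cdot)\|_{L^a(\cA_j)}\lesssim\rho^{\frac3a-2}$ for $1\leq a<2$, and by interpolation $\|K(x,\cdot)\|_{L^{3/2,1}(\cA_j)}\lesssim1$. This bound and the case $a=1$ yield \eqref{K2}.
\end{proof}

The next proposition links Theorem \ref{glob} to the Besov scale.

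\begin{prop}\label{embed}
Let $u_0$ be axisymmetric and divergence free. If $u_0\in B^2_{3,1}$, then {\rm(b)} holds. If $u_0\in B^{\frac43+\frac2p}_{p,\infty}$ with $3<p\leq\infty$, then {\rm(c)} holds.
\end{prop}

\begin{proof}
Since $\Delta_j\omega_0$ vanishes on the axis, Bernstein's inequality in the variables $(x_1,x_2)$ gives
$$
|\Delta_j\omega_0(x)|\lesssim r\,2^{j(1+\frac2p)}\|\Delta_j\omega_0(\cdot,z)\|_{L^p(\RR^2)}.
$$
Therefore, for $k\geq0$,
\begin{equation}\label{hardy}
\|f_0\|_{L^p(\cA_k)}\lesssim2^k\sum_{j\geq-1}\min\big(1,2^{(j-k)(1+\frac2p)}\big)\|\Delta_j\omega_0\|_{L^p}.
\end{equation}
For $p=3$ we sum over $k$ and find $\sum_{k\geq0}\|f_0\|_{L^3(\cA_k)}\lesssim\|\omega_0\|_{B^1_{3,1}}$, which implies (b).

Let $p>3$. Then $\omega_0\in C^\alpha$ with $\alpha=\frac13-\frac1p$, so $|\omega_0|\leq C_0r^\alpha$. If $p=\infty$, we conclude because $r^{-2/3}\in L^{3,\infty}(Q_b)$. If $p<\infty$, \eqref{hardy} gives $\|f_0\|^p_{L^p(\cA_k)}\leq C_02^{k(\frac{2p}3-2)}$. For $n\geq0$ and $H=2^{2n/3}$, Chebyshev's inequality in $\{r>2^{-n}\}$ then yields
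$$
\big|Q_b\cap\{|f_0|>H\}\big|\lesssim2^{-2n}+C_0H^{-p}\sum_{0\leq k<n}2^{k(\frac{2p}3-2)}\leq C_0H^{-3}.\qedhere
$$
\end{proof}

\begin{rema}\label{example}
Fix a nonzero $\phi\geq0$ in $C_c^\infty(]1,2[^2)$ and put
$$
w_m=m^{-\frac13}\sum_{i=1}^m4^m2^i\phi(8^mr,8^iz)\,re_\theta.
$$
Then $\|w_m\|_{L^3}\lesssim8^{-m}$ and $\|\nabla^2w_m\|_{L^3}\lesssim8^m$, so $\|w_m\|_{B^1_{3,1}}\lesssim1$. On the other hand $\|w_m/r\|_{L^{3,1}}\approx m^{2/3}$ and $\|w_m\|_{L^\infty}\approx m^{-1/3}$. Thus $\omega_0=\sum_nn^{-2}w_{n^6}$ is the compactly supported vorticity of a field of $B^2_{3,1}$ which satisfies neither (a) nor (c).
\end{rema}

\section{Proof of Theorem \ref{glob}}

By Proposition \ref{local} we have to bound $D$ and $U$ on bounded subintervals of $[0,T^*[$. We begin with an energy estimate which does not use the symmetry.

\begin{prop}\label{energy}
For $t<T^*$, $x_0\in\RR^3$ and $R\geq D(t)$,
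$$
\int_{B(x_0,R)}|u(t)|^2dx\lesssim R^3\|u_0\|_{L^\infty}^2.
$$
\end{prop}

\begin{proof}
Fix $R$ and let $E(t)=\sup_{x_0}\int_{B(x_0,R)}|u(t)|^2$. A ball of radius $R'\geq R$ carries an energy $O((R'/R)^3E)$. Let $\phi\geq0$ be equal to $1$ on $B(x_0,R)$ and supported in $B(x_0,2R)$, with $\phi+R|\nabla\phi|\lesssim1$. Then
$$
\frac d{dt}\int\phi|u|^2=\int(|u|^2+2\pi)\,u\cdot\nabla\phi,
$$
and a constant may be subtracted from $\pi$. On $B(x_0,2R)$ write $\pi=\pi_1+\pi_2$, where
$$
\pi_1=(-\Delta)^{-1}\diver\diver(\mathbf 1_{B(x_0,4R)}u\otimes u).
$$
We have $\|\pi_1\|_{L^2}\lesssim\|u\|_{L^\infty}E^{1/2}$ and
$$
|\nabla\pi_2|\lesssim\int_{|y-x_0|>4R}\frac{|u(y)|^2}{|y-x_0|^4}dy\lesssim R^{-4}E.
$$
So the oscillation of $\pi_2$ is $O(R^{-3}E)$, and $\frac d{dt}\int\phi|u|^2\lesssim R^{-1}\|u\|_{L^\infty}E$. Integrating in time and taking the supremum over $x_0$, we obtain
$$
E(t)\lesssim R^3\|u_0\|^2_{L^\infty}+R^{-1}\int_0^t\|u\|_{L^\infty}E\,d\tau.
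$$
Gronwall's lemma concludes, since $\int_0^t\|u\|_{L^\infty}\leq R$.
\end{proof}

Each of (a), (b), (c) implies that $f_0$ is bounded in $L^{3,\infty}(Q_b)$, hence in $L^{5/2}(Q_b)$, uniformly in $b$. This is all that the velocity bound requires.

\begin{prop}\label{velocity}
If $\sup_b\|f_0\|_{L^{5/2}(Q_b)}<\infty$, then for $t<T^*$
$$
\|u(t)\|_{L^\infty}\leq C_0D(t)\leq C_0e^{C_0t}.
$$
\end{prop}

\begin{proof}
Write $D=D(t)$ and fix $x$. Suppose first that $r\geq3D$. By \eqref{cauchy} and \eqref{flow}, $|\omega(t)|\leq2\|\omega_0\|_{L^\infty}$ on $B(x,D)$. Then \eqref{locBS} with $\ell=D$ gives $|u(t,x)|\leq C_0D$, the first term being controlled by Proposition \ref{energy}.

Suppose now that $r<3D$, and set
$$
\varrho=\max(r,D^{\frac13}),\qquad\ell=(D/\varrho)^{\frac12}.
$$
Then $\ell\leq D^{1/3}\leq\varrho\leq3D$. Rotating $B(x,\ell)$ about the axis produces at least $c\varrho/\ell$ disjoint balls. They carry the same energy and lie in a ball of radius $4D$. Hence
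$$
\ell^{-3}\int_{B(x,\ell)}|u|\leq C_0\ell^{-\frac32}\big(D^3\ell/\varrho\big)^{\frac12}=C_0D.
$$
For $r'\geq1$ we have $|f_0|\leq\|\omega_0\|_{L^\infty}/r'$, and $\int_1^\infty r'^{-3/2}dr'<\infty$. So the integral of $|f_0|^{5/2}$ over a horizontal slab of unit width is at most $C_0$. By \eqref{transport} and \eqref{flow},
$$
\int_{|z'-z|\leq D}|f(t)|^{\frac52}dy\leq\int_{|z'-z|\leq2D}|f_0|^{\frac52}dy\leq C_0D.
$$
It follows from \eqref{pot} that
$$
\int_{B(x,\ell)}\frac{|\omega(t,y)|}{|x-y|^2}dy\leq C_0\varrho^{\frac35}\ell^{\frac15}D^{\frac25}=C_0(\varrho D)^{\frac12}\leq C_0D.
$$
In view of \eqref{locBS} we have proved $D'=\|u\|_{L^\infty}\leq C_0D$, and the result follows.
\end{proof}

We can now control the stretching.

\begin{prop}\label{stretch}
Assume {\rm(a)}, {\rm(b)} or {\rm(c)}. For $t<T^*$,
$$
\|u^r(t)/r\|_{L^\infty}\leq C_0e^{C_0t}\big(1+L(t)\big).
$$
\end{prop}

\begin{proof}
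Fix $x$ and apply \eqref{ur}. The term $\|u\|_{L^\infty}$ has just been estimated. The part of $f(t)$ carried by particles starting in $\{r>1\}$ is bounded by $\|\omega_0\|_{L^\infty}$, so it contributes at most $C_0$ by \eqref{K1}. The other particles which lie in the support of $K(x,\cdot)$ at time $t$ come from $O(D(t))$ cylinders $Q_b$. It is therefore enough to prove, uniformly in $b$ and $x$, that
$$
J:=\int K(x,y)g(y)dy\leq C_0(1+L),\qquad g=\big(|f_0|\mathbf 1_{Q_b}\big)\circ X(t,\cdot)^{-1}.
$$

In case (a), this follows from \eqref{K1}.

In case (b), write $g=\sum_{k\geq0}g_k$, where $g_k$ is carried by the particles starting in $\cA_k$. By \eqref{flow}, $g_k$ is supported in $O(1+L)$ shells $\cA_j$. Applying \eqref{K2} in each of them, we get
$$
J\lesssim(1+L)\sum_{k\geq0}\|g_k\|_{L^{3,\infty}}=(1+L)\sum_{k\geq0}\|f_0\|_{L^{3,\infty}(Q_b\cap\cA_k)}.
$$

In case (c), \eqref{flow} shows that $g\leq C_0e^Lr^{\alpha-1}$ and that $g$ vanishes for $r>e^L$. Let $n\geq0$ be the least integer with $2^{n\alpha}\geq e^L$. By \eqref{K2}, the shells with $j\geq n$ contribute at most $C_0e^L\sum_{j\geq n}2^{-j\alpha}\leq C_0$. At most $C_0(1+L)$ other shells meet the support of $g$, and each contributes $O(\|f_0\|_{L^{3,\infty}(Q_b)})$.
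\end{proof}

By Gronwall's lemma, $L$ is bounded on bounded subintervals of $[0,T^*[$. The last estimate is essentially contained in \cite{AHK10}; we include a short proof.

\begin{prop}\label{lip}
For every axisymmetric divergence free $u_0\in B^1_{\infty,1}$ and $t<T^*$,
$$
\|\omega(t)\|_{B^0_{\infty,1}}\lesssim\|u_0\|_{B^1_{\infty,1}}e^{L(t)}\big(1+U(t)\big).
$$
\end{prop}

\begin{proof}
Let $c_n=2^n\|\Delta_nu_0\|_{L^\infty}$, $Y=X(t,\cdot)^{-1}$ and $m(y)=r(X(t,y))/r(y)$. By \eqref{cauchy} we have $\omega(t)=\sum_n\tilde\omega_n$, where
$$
\tilde\omega_n=(m\,\Delta_n\omega_0)\circ Y=(\nabla X\,\Delta_n\omega_0)\circ Y.
$$
The first expression gives $\|\tilde\omega_n\|_{L^\infty}\lesssim e^Lc_n$. Moreover $m+r|\nabla m|\lesssim e^U$, while $|\Delta_n\omega_0|\lesssim r2^nc_n$. Hence $\|\nabla\tilde\omega_n\|_{L^\infty}\lesssim e^{2U}2^nc_n$.

Since $\det\nabla X=1$ and pull-back commutes with exterior differentiation, the second expression gives
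$$
\tilde\omega_n=\curl\big((\nabla Y)^T(\Delta_nu_0)\circ Y\big)
$$
in the sense of distributions. Thus $\|\Delta_j\tilde\omega_n\|_{L^\infty}\lesssim2^{j-n}e^Uc_n$. Altogether,
$$
\|\Delta_j\tilde\omega_n\|_{L^\infty}\lesssim c_n\min\big(e^L,2^{-|j-n|}e^{2U}\big),
$$
and it remains to sum over $j$ and then over $n$.
\end{proof}

As $U'=\|\nabla u\|_{L^\infty}\lesssim\|u\|_{L^\infty}+\|\omega\|_{B^0_{\infty,1}}$, Gronwall's lemma shows that $U$ is also bounded on bounded subintervals of $[0,T^*[$. Hence $T^*=\infty$, and Theorem \ref{glob} is proved.\qed

\section{Proof of Theorems \ref{blow} and \ref{main}}

For each $T<1$ we construct a solution on $[0,T]$ whose strain near the origin is at least $c(1-t)^{-2}-1$, and whose datum satisfies \eqref{logdata} uniformly in $T$. We then let $T$ tend to $1$. The unknown is $g=-f$, so that
$$
\omega=g\,(x_2,-x_1,0),\qquad u=\curl(-\Delta)^{-1}\omega.
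$$

The construction involves a large constant $A$ and a small constant $\eps\in]0,\frac1{100}]$. Until the end of the proof of Proposition \ref{invariant}, implicit constants are absolute: they depend on none of $A,\eps,T$.

For $t\in[0,T]$ set
$$
\Lambda(t)=\frac1{\eps^2(1-t)},\qquad\kappa(t)=\frac{\Lambda(t)-1}\eps,\qquad\hbox{so that}\quad\kappa'=\eps\Lambda^2.
$$
We extend $\Lambda$ and $\kappa$ continuously by constants outside $[0,T]$. With $k=k(x)=\log(1/|x|)$, define
$$
\lambda(t,|x|)=1+\eps\min\big(k_+,\kappa(t)\big).
$$
This weight is nondecreasing in $t$, nonincreasing in $|x|$, and
\begin{equation}\label{slow}
\lambda(t,\rho')\leq\lambda(t,\rho)\big(1+|\log(\rho/\rho')|\big).
\end{equation}
The vorticity at scale $|x|$ will have size $\eps\lambda$, whereas the strain produced there by the larger scales will be at least $c\lambda^2-1$. This makes the flow almost linear at each scale.

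For $z>0$ let
$$
h(t,x)=t+\log(r/z),\qquad\Gamma_t=\{z>0,\ r<e^{-t}z\},\qquad\delta=\min(1,|h|),
$$
with $\delta=1$ on the axis. For $t\in[0,1]$ and $x\in\Gamma_t$ we have ${\rm dist}(x,\partial\Gamma_t)\approx\delta|x|$. The value of $g$ on the moving cone $\{h=0\}$ will be
$$
F(t,x)=\frac{\eps(1+\eps k)}{|x|}\,\chi(k)\,\chi(\kappa(t)-k)\,\chi(t+1)\,\chi(3-t),
$$
where $\chi(s)=\min(1,s_+)$. Note that $M:=\sup F$ is finite, and that $1+\eps k=\lambda$ on the support of $F$.

Let $\cF$ be the set of measurable functions $g(t,r,z)$ on $]0,T[\times\RR^3$ which are odd in $z$, nonnegative for $z>0$, and satisfy for almost every $t$:
\begin{itemize}
\item[(F1)] $|g|\leq M$, and $g=0$ for $|x|\geq2$;
\item[(F2)] $\|g(t)\|_{L^{5/2}(\{\rho\leq|x|\leq2\rho\})}\leq A\eps\lambda(t,\rho)\rho^{\frac15}$ for all $\rho>0$;
\item[(F3)] $g(t)$ is locally Lipschitz in $\Gamma_t\cap\{r>0\}$, and there
$$g+r|\nabla g|\leq A\eps\lambda\,|x|^{-\frac14}r^{-\frac34};$$
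\item[(F4)] $g\geq A^{-1}\eps\lambda/|x|$ where $-\frac12<h<0$ and $4\leq k\leq\kappa(t)-4$.
\end{itemize}
This set is convex, closed and bounded in $L^2$, hence weakly compact. If $A$ exceeds an absolute constant, it is not empty: it contains the odd extension of $F\,\chi(2-2|h|)$. By (F1), the velocity associated with $g\in\cF$ is bounded and log-Lipschitz. Its flow preserves the measure, the axis and the plane $\{z=0\}$.

We first describe this velocity. Let $S={\rm diag}(1,1,-2)$ and
$$
\sigma(t,\rho)=\frac3{8\pi}\int_{|y|>\rho}\frac{r'^2z'}{|y|^5}g(t,y)\,dy.
$$
The function $\sigma$ is nonnegative, nonincreasing and Lipschitz in $\rho$. When no argument is displayed, $\sigma$ and $\lambda$ are evaluated at $(t,|x|)$.

\begin{prop}\label{elliptic}
There is a constant $C_A$, depending only on $A$, such that for $g\in\cF$ and almost every $t\in[0,T]$ the following hold with $\mu=C_A\eps\lambda$:
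\begin{gather}
|u-\sigma Sx|\leq\mu|x|,\qquad|\nabla u-\sigma S|\leq\mu\,\delta^{-\frac45}\ \hbox{ in }\Gamma_t,\label{U1}\\
|u^r/r-\sigma|\leq\mu,\qquad|u^z/z+2\sigma|\leq\mu\ \hbox{ if }r\leq10z,\label{U2}\\
\lambda^2\leq C_A(1+\sigma),\qquad\sigma(t,\rho)-\sigma(t,2\rho)\leq C_A\eps\lambda(t,2\rho).\label{U3}
\end{gather}
\end{prop}

\begin{proof}
By (F2) and H\"older's inequality,
\begin{equation}\label{shell}
\int_{\rho\leq|y|\leq2\rho}|\omega|\,dy\lesssim A\eps\lambda(t,\rho)\rho^3,
\end{equation}
which gives the second part of \eqref{U3}. Next let $m=\min(k_+,\kappa)$, so that $\int_0^m\eps(1+\eps k')dk'=(\lambda^2-1)/2$. Condition (F4) applies to all $k'\in[0,m]$ outside a set of length at most $8$. Hence $\lambda^2\leq1+16\eps\lambda+CA\sigma$, and \eqref{U3} is proved.

Fix $x$, put $\rho=|x|$, and write $u=u_1+u_2$, where $u_1$ and $u_2$ are generated by the vorticity in $\{|y|>4\rho\}$ and in $\{|y|\leq4\rho\}$ respectively. By symmetry $u_1(0)=0$ and $\nabla u_1(0)$ is a multiple of $S$. On the axis,
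$$
u_1^z(x')=-\frac1{4\pi}\int_{|y|>4\rho}\frac{r'^2g(y)}{|x'-y|^3}dy,
$$
so that $\nabla u_1(0)=\sigma(t,4\rho)S$. By \eqref{shell}, $|\nabla^2u_1|\lesssim A\eps\lambda/\rho$ on $B(0,2\rho)$. Thus $u_1$ satisfies both bounds in \eqref{U1}.

From (F2) and \eqref{slow} we get $\|g\|_{L^{5/2}(B(0,4\rho))}\lesssim A\eps\lambda\rho^{1/5}$. So \eqref{pot} gives
\begin{equation}\label{near}
\int_{B(x,\ell)\cap B(0,4\rho)}\frac{|\omega(y)|}{|x-y|^2}dy\lesssim A\eps\lambda\,\rho^{\frac45}\ell^{\frac15},\qquad\ell\leq10\rho.
\end{equation}
In particular $|u_2(x)|\lesssim A\eps\lambda\rho$.

Now let $x\in\Gamma_t$ and $\ell_0=\frac12{\rm dist}(x,\partial\Gamma_t)\approx\delta\rho$. On $B(x,\ell_0)$, (F3) gives $|\omega|+r|\nabla\omega|\lesssim A\eps\lambda(r/\rho)^{1/4}$. Distinguishing whether $|x-y|\leq r(x)/2$ or not, we deduce that on this ball
$$
|\omega|\lesssim A\eps\lambda,\qquad|\omega(y)-\omega(x)|\lesssim A\eps\lambda\big(|x-y|/\rho\big)^{\frac14}.
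$$
The kernel of $\nabla u_2$ has zero mean on spheres, so the ball contributes $O(A\eps\lambda)$ to $\nabla u_2(x)$. Summing \eqref{near} over dyadic $\ell\geq\ell_0$, we see that its complement contributes $O(A\eps\lambda(\rho/\ell_0)^{4/5})$. This proves \eqref{U1}.

After increasing $C_A$, the first bound in \eqref{U1} implies \eqref{U2}, except for $u^r/r$ in the region $r<|x|/10$. There we may assume $z>0$. Then $x\in\Gamma_t$ and $\delta=1$, and we apply the second bound to $u^r/r=e_\theta\cdot(e_\theta\cdot\nabla)u$.
\end{proof}

We extend $u$, $\sigma$ and $\mu$ by zero for $t\notin[0,T]$. By Proposition \ref{elliptic} there is a number $\eta=C'_A\eps$, with $C'_A$ depending only on $A$, such that
\begin{gather}
\mu\leq\eta\,\frac{1+\sigma}\lambda,\qquad\kappa'\leq\eta(1+\sigma)\ \hbox{ where }k\geq\kappa(t)-1,\label{eta1}\\
1+\sigma(t,\rho)\leq(1+\eta)\big(1+\sigma(t,2\rho)\big),\qquad|u|\leq\eta|x|\ \hbox{ for }|x|\geq1.\label{eta2}
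\end{gather}
For the last bound we used $\sigma(t,2)=0$. From now on we require $\eta\leq\frac1{100}$. Then $|u|\leq3(1+\sigma)|x|$. Along a trajectory lying in $\{r>0,z>0\}$ and for $t\in[-1,3]$, \eqref{U2} gives
\begin{equation}\label{cross}
\frac{dh}{dt}\geq1+3\sigma-2\mu\geq\frac{1+\sigma}2\qquad\hbox{whenever }h\leq1.
\end{equation}
So the trajectory through $(t,x)$ meets $\{h=0\}$ at most once during $[-1,3]$. If it does, at $(t_*,x_*)$, we set
$$
\cT g(t,x)=F(t_*,x_*).
$$
Otherwise we set $\cT g(t,x)=0$, and we extend $\cT g$ as an odd function of $z$. By construction $\cT g$ is constant along trajectories. It is continuous in $\{r>0,z>0\}$, because the crossing is transversal and $F$ vanishes for $t=-1$ and $t=3$.

\begin{prop}\label{invariant}
There is an absolute constant $A$ such that, if $\eps$ is small enough, then $\cT(\cF)\subset\cF$ for every $T\in]0,1[$.
\end{prop}

\begin{proof}
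Let $\tilde g=\cT g$ and $t\in[0,T]$. Using only $\eta\leq\frac1{100}$, we shall prove (F1)--(F4) for $\tilde g$ with absolute constants in place of $A$. It then suffices to choose $A$ larger than these constants, and afterwards $\eps$ so small that $C'_A\eps\leq\frac1{100}$. We denote by $X(s)$ the trajectory with $X(t)=x$.

\smallskip
\emph{Step 1: proof of} (F1) \emph{and} (F4). Clearly $|\tilde g|\leq M$. If $\tilde g(t,x)\neq0$ then $|x_*|\leq1$, and \eqref{eta2} gives $|x|\leq e^\eta<2$.

Suppose that $-\frac12<h(t,x)<0$. By \eqref{cross} the trajectory crosses the cone, with $\int_t^{t_*}(1+\sigma)ds\leq1$. Hence $0\leq t_*\leq2$ and $|k(x_*)-k(x)|\leq3$. If $4\leq k(x)\leq\kappa(t)-4$, all the cut-offs in $F(t_*,x_*)$ are equal to $1$, and $\tilde g(t,x)\gtrsim\eps\lambda/|x|$.

\smallskip
\emph{Step 2: the trajectories inside the cone.} Let $x\in\Gamma_t$ with $r>0$ and $\tilde g(t,x)>0$, so that $t<t_*<3$. Put $\lambda_*=1+\eps k(x_*)$ and, integrating along the trajectory,
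$$
\tau=\int_t^{t_*}\sigma\,ds,\qquad\cE=\int_t^{t_*}\mu\,ds\leq\eta(3+\tau).
$$
By \eqref{U2},
\begin{equation}\label{hyp}
|\log(r_*/r)-\tau|\leq\cE,\qquad|\log(z_*/z)+2\tau|\leq\cE.
\end{equation}
Since $r_*\approx z_*\approx|x_*|$ and $z\approx|x|$, it follows that $e^{3\tau}\lesssim e^{2\cE}|x|/r$. Consequently
\begin{equation}\label{tau}
\frac1{|x_*|}\lesssim e^{3\cE}|x|^{-\frac13}r^{-\frac23},\qquad\tau\leq C+\frac12\log\frac{|x|}r.
\end{equation}

We claim that
\begin{equation}\label{front}
k(x)\leq\kappa(t)+4.
\end{equation}
Indeed, let $\zeta(s)=-\log z(X(s))-\kappa(s)$. Inside the cone we have $\zeta-1\leq k-\kappa\leq\zeta$. As long as $\zeta\geq1$, \eqref{U2} and \eqref{eta1} give $\zeta'\geq2\sigma-2\eta(1+\sigma)\geq-1$. If $\zeta(t)>4$, then $\zeta(t_*)>1$, so $k(x_*)>\kappa(t_*)$ and $F(t_*,x_*)=0$. This contradiction proves \eqref{front}. Together with \eqref{hyp} it implies
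\begin{equation}\label{lamstar}
\lambda_*\lesssim\lambda(t,|x|)(1+\tau).
\end{equation}

\smallskip
\emph{Step 3: proof of} (F3). Keep the notation of Step 2. Let $x'$ be close to $x$, with trajectory $X'$ and crossing time $t'_*$. Let $s_0\leq s_1$ be the times $t_*,t'_*$ in increasing order.

For $t\leq s<s_0$ the segment $[X(s),X'(s)]$ lies in $\Gamma_s$. On this segment $\delta$ is at least the smaller of its values at the endpoints, because the cones $\{h\leq-c\}$ are convex. By \eqref{eta1} and \eqref{cross}, along either trajectory
$$
\int_{\{-1<h<0\}}\mu\,\delta^{-\frac45}ds\leq2\eta\int_{-1}^0|h|^{-\frac45}dh=10\eta.
$$
The largest eigenvalue of $S$ is $1$. Hence \eqref{U1} and Gronwall's lemma give, for $x'$ close enough to $x$,
$$
w:=|X(s_0)-X'(s_0)|\lesssim e^{\tau+\cE}|x-x'|\lesssim e^{2\cE}\frac{|x_*|}r|x-x'|.
$$
At time $s_0$ one trajectory is on the cone, and the other has $|h|\lesssim w/|x_*|$. By \eqref{cross}, along the latter $\int_{s_0}^{s_1}(1+\sigma)ds\lesssim w/|x_*|$. Near $(t_*,x_*)$, the definition of $F$ and \eqref{eta1} show that
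$$
|\nabla F|\lesssim\frac{\eps\lambda_*}{|x_*|^2},\qquad\Big|\frac{dF}{ds}\Big|\lesssim(1+\sigma)\frac{\eps\lambda_*}{|x_*|}\quad\hbox{along trajectories}.
$$
Therefore $|\tilde g(t,x)-\tilde g(t,x')|\lesssim\eps\lambda_*w/|x_*|^2$. Also $\tilde g(t,x)\leq\eps\lambda_*/|x_*|$. In view of \eqref{tau},
\begin{equation}\label{key}
\tilde g+r|\nabla\tilde g|\lesssim\eps\lambda_*\,e^{5\cE}|x|^{-\frac13}r^{-\frac23}.
\end{equation}
By \eqref{tau}, \eqref{lamstar} and $\eta\leq\frac1{100}$, we have $\lambda_*e^{5\cE}\lesssim\lambda\,(|x|/r)^{1/12}$. This gives (F3) on the open set where $\tilde g(t)>0$, and then in all of $\Gamma_t\cap\{r>0\}$ since $\tilde g(t)$ is continuous there.

\smallskip
\emph{Step 4: proof of} (F2). Inside $\Gamma_t$ the bound follows from Step 3, because $\frac34\cdot\frac52<2$. Consider then a point with
$$
\rho\leq|x|\leq2\rho,\qquad z>0,\qquad h(t,x)\geq0,\qquad\tilde g(t,x)>0.
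$$
Now $-1<t_*\leq t$. On $[t_*,t]$ we have $h\geq0$, hence $|X|\approx r(X)$, and \eqref{U2} gives $\frac d{ds}\log r(X)\geq\frac12(1+\sigma)-1$. Thus $|X(s)|\lesssim\rho$ on $[t_*,t]$, and
\begin{equation}\label{out}
\int_{t_*}^t\big(1+\sigma(s,|X(s)|)\big)ds\leq C+2\log\frac\rho{|x_*|}.
\end{equation}
Let $\rho_j=2^{-j}\rho$, and let $V_j$ be the set of these points for which $\rho_j\leq|x_*|<2\rho_j$. It is empty unless $j\geq-C$. For $x\in V_j$, \eqref{eta2} and \eqref{out} give
$$
\int_{t_*}^t\big(1+\sigma(s,\rho_j)\big)ds\lesssim n_j:=(1+|j|)(1+\eta)^{|j|}.
$$
So all the crossing times of the points of $V_j$ are covered by $O(n_j)$ intervals, on each of which $\int(1+\sigma(s,\rho_j))ds\leq1$. For $|y|\geq\rho_j$ we have $|u(s,y)|\leq3(1+\sigma(s,\rho_j))|y|$. Hence a particle which meets $B(0,2\rho_j)$ during such an interval lies in $B(0,2e^3\rho_j)$ at the end of that interval. Since the flow preserves the measure,
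$$
|V_j|\lesssim n_j\rho_j^3.
$$
On $V_j$ we have $\tilde g\lesssim\eps\lambda(t,\rho)(1+|j|)/\rho_j$, by \eqref{slow}. We conclude that
$$
\sum_j\int_{V_j}\tilde g^{\frac52}dx\lesssim\big(\eps\lambda(t,\rho)\big)^{\frac52}\rho^{\frac12}\sum_{j\geq-C}(1+|j|)^{\frac52}n_j2^{-\frac j2}.
$$
The series is bounded by an absolute constant, and (F2) follows.
\end{proof}

From now on $A$ and $\eps$ are fixed. Constants may depend on them, but not on $T$.

\begin{prop}\label{fixed}
For every $T\in]0,1[$ the system {\rm(E)} has a bounded axisymmetric solution $u\in\mathcal C([0,T];H^1)$ whose initial vorticity is supported in $\{|x|\leq2\}$ and satisfies \eqref{logdata}, and such that
\begin{equation}\label{lower}
u^r/r\geq c(1-t)^{-2}-1\qquad\hbox{a.e. in }\{0<t<T,\ |x|<e^{-\kappa(t)}\}.
\end{equation}
The constants $c>0$, $C$ and $N$ do not depend on $T$.
\end{prop}

\begin{proof}
Let $g_n\rightharpoonup g$ in $\cF$. By (F1) the convergence is weak-$*$ in $L^\infty$, and the velocities $u_n$ are uniformly bounded and log-Lipschitz. Moreover $\int_{t_1}^{t_2}u_n(s,x)ds\to\int_{t_1}^{t_2}u(s,x)ds$ for all $t_1,t_2,x$. By Ascoli's theorem and Osgood's uniqueness theorem, the flows converge locally uniformly. By \eqref{cross}, and since $F$ vanishes for $t=-1$ and $t=3$, we get $\cT g_n\to\cT g$ pointwise in $\{r>0,z\neq0\}$, hence in $L^2$. The weak topology is metrizable on $\cF$, so $\cT$ is weakly continuous. The Schauder--Tychonoff theorem provides $g\in\cF$ with $g=\cT g$.

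This function is transported by its own velocity. Thus $g\in\mathcal C([0,T];L^2)$ and $\partial_tg+\diver(gu)=0$. Consequently, in the sense of distributions,
$$
\partial_t\omega+u\cdot\nabla\omega=g\,(u^2,-u^1,0)=\omega\cdot\nabla u,
$$
and $u\in\mathcal C([0,T];H^1)$ solves (E). Where $k\geq\kappa(t)$ we have $\lambda=\Lambda(t)$. There \eqref{U2}, \eqref{U3} and \eqref{eta1} give
$$
u^r/r\geq\tfrac12(1+\sigma)-1\geq\Lambda^2/(2C_A)-1,
$$
which is \eqref{lower}.

It remains to estimate $g_0=g(0)$ for $z>0$. The particles are at rest for negative times. So outside $\Gamma_0$ we have $g_0(x)=F(\log(z/r),x)$. This function is Lipschitz, does not depend on $T$, and vanishes unless $z\geq r/e$ and $e^{-\kappa(0)}\leq|x|\leq1$.

Inside $\Gamma_0$ we use \eqref{key}, with a better bound for $\cE$. Let $g_0(x)>0$. By \eqref{front}, $|x|\geq e^{-\kappa(0)-4}$. By \eqref{tau} and \eqref{lamstar}, both $\tau$ and $\lambda_*$ are $O(\log(4/r))$. Put $\tau(s)=\int_0^s\sigma$ along the trajectory. For $0\leq s<\min(t_*,T)$, \eqref{U2}, \eqref{eta1} and \eqref{front} give
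$$
\tau(s)-C\leq k(X(s))\leq\kappa(s)+4.
$$
Hence $\lambda(s,|X(s)|)\gtrsim1+\eps\tau(s)$, and \eqref{eta1} yields
$$
\cE\lesssim\int_0^{\min(t_*,T)}\frac{1+\tau'(s)}{1+\eps\tau(s)}ds\lesssim\log(2+\tau).
$$
Inserting this in \eqref{key}, we obtain $g_0+r|\nabla g_0|\lesssim r^{-2/3}\log^N(4/r)$ for some $N$. As $g_0$ is continuous across $\partial\Gamma_0$ away from the origin, \eqref{logdata} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{blow}]
Take $T_n\uparrow1$, and let $u_n$ be the corresponding solutions. By \eqref{logdata} their initial vorticities are equicontinuous. A subsequence converges uniformly to a field $\omega_0$, which is supported in $\{|x|\leq2\}$ and satisfies \eqref{logdata}. Its Biot--Savart velocity $u_0$ is in $L^2\cap L^\infty$, and $u_n(0)\to u_0$ in $L^2$.

Let $p>3$ and $0<|a|\leq\frac12$. We use the bound on $\omega_0$ where $r\leq2|a|$, and the bound on $\nabla\omega_0$ elsewhere. Since $2p/3>2$, this gives
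$$
\|\omega_0(\cdot+a)-\omega_0\|_{L^p}\lesssim|a|^{\frac13+\frac2p}\log^N(1/|a|).
$$
Hence $\|\Delta_ju_0\|_{L^p}\lesssim2^{-j(\frac43+\frac2p)}(j+2)^N$, and $u_0\in B^s_{p,q}$ for all $s<\frac43+\frac2p$. In particular $u_0\in B^{7/4}_{4,1}$. Let $u$ be the solution given by Proposition \ref{local}.

Suppose that $T^*>1$. On $[0,1]$ the vorticity of $u$ is bounded and has bounded support. As $u(t)\in L^4$, the velocity is given by the Biot--Savart law, so $u\in\mathcal C([0,1];H^1)$. The energy estimate for the difference of two solutions gives
$$
\|u_n(t)-u(t)\|_{L^2}\leq e^{U(1)}\|u_n(0)-u_0\|_{L^2},\qquad t\leq T_n.
$$
For $t\leq T_n$ the value $\kappa(t)$ does not depend on $n$, so we may pass to the limit in \eqref{lower}. We find $\|\nabla u(t)\|_{L^\infty}\geq c(1-t)^{-2}-1$ for almost every $t<1$. This contradicts the boundedness of $\nabla u$ on $[0,1]\times\RR^3$. Therefore $T^*\leq1$.
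\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume (ii). If $p\leq3$, then \eqref{adm} gives $B^s_{p,q}\hookrightarrow B^2_{3,1}$. If $p>3$, then $B^s_{p,q}\hookrightarrow B^{4/3+2/p}_{p,\infty}$. In both cases Proposition \ref{embed} and Theorem \ref{glob} show that $T^*=\infty$, and Proposition \ref{local} gives (i).

If (ii) fails, then $1+\frac3p\leq s<\frac43+\frac2p$, which forces $p>3$. The datum of Theorem \ref{blow} then belongs to $B^s_{p,q}$, and (i) fails.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AHK07} H. Abidi, T. Hmidi and S. Keraani, \emph{On the global existence for the axisymmetric Euler equations}, arXiv:math/0703144.

\bibitem{AHK10} H. Abidi, T. Hmidi and S. Keraani, \emph{On the global well-posedness for the axisymmetric Euler equations}, Math. Ann. 347 (2010), 15--41.

\bibitem{BCD} H. Bahouri, J.-Y. Chemin and R. Danchin, \emph{Fourier Analysis and Nonlinear Partial Differential Equations}, Grundlehren Math. Wiss. 343, Springer, 2011.

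\bibitem{BC} J. Bang and A. Cheskidov, \emph{Sharp finite-time blow-up for unforced axisymmetric Euler without swirl via multiscale data}, arXiv:2611.18151.

\bibitem{Chae} D. Chae, \emph{Local existence and blow-up criterion for the Euler equations in the Besov spaces}, Asymptot. Anal. 38 (2004), 339--358.

\bibitem{Chen} J. Chen, \emph{Asymptotically self-similar blowup for 3D incompressible Euler with $C^{1,1/3-}$ velocity, I and II}, arXiv:2605.15149 and arXiv:2605.15130.

\bibitem{CMZ} D. C\'ordoba, L. Mart\'inez-Zoroa and F. Zheng, \emph{Finite time singularities to the 3D incompressible Euler equations for solutions in $C^\infty(\RR^3\setminus\{0\})\cap C^{1,\alpha}\cap L^2$}, arXiv:2308.12197.

\bibitem{Dan} R. Danchin, \emph{Axisymmetric incompressible flows with bounded vorticity}, Russian Math. Surveys 62 (2007), 475--496.

\bibitem{Elg} T. M. Elgindi, \emph{Finite-time singularity formation for $C^{1,\alpha}$ solutions to the incompressible Euler equations on $\RR^3$}, Ann. of Math. 194 (2021), 647--727.

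\bibitem{Gal} Th. Gallay, \emph{Infinite energy solutions of the two-dimensional Navier--Stokes equations}, Ann. Fac. Sci. Toulouse Math. 26 (2017), 979--1027.

\bibitem{KS} A. Kiselev and V. \v Sver\'ak, \emph{Small scale creation for solutions of the incompressible two-dimensional Euler equation}, Ann. of Math. 180 (2014), 1205--1220.

\bibitem{PP} H. C. Pak and Y. J. Park, \emph{Existence of solution for the Euler equations in a critical Besov space $B^1_{\infty,1}(\RR^n)$}, Comm. Partial Differential Equations 29 (2004), 1149--1166.

\bibitem{SWZZ} F. Shao, D. Wei, P. Zhang and Z. Zhang, \emph{Self-similar blow-up solutions of $d$-dimensional incompressible Euler equations with $C^{1,(1-2/d)-}$ velocity}, arXiv:2605.19716.

\bibitem{SWZ} F. Shao, D. Wei and Z. Zhang, \emph{Global regularity of axisymmetric Euler equations without swirl in higher dimensions}, 2026.

\bibitem{SY} T. Shirota and T. Yanagisawa, \emph{Note on global existence for axially symmetric solutions of the Euler system}, Proc. Japan Acad. Ser. A 70 (1994), 299--304.

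\bibitem{Shk} S. Shkoller, \emph{Incompressible Euler blowup below the $C^{1,\frac13}$ threshold}, arXiv:2603.10945.

\bibitem{UY} M. R. Ukhovskii and V. I. Yudovich, \emph{Axially symmetric flows of ideal and viscous fluids filling the whole space}, J. Appl. Math. Mech. 32 (1968), 52--61.

\bibitem{Vis} M. Vishik, \emph{Hydrodynamics in Besov spaces}, Arch. Rational Mech. Anal. 145 (1998), 197--214.

\bibitem{Yang} C. Yang, \emph{Finite-time blow-up with bounded vorticity for the three-dimensional incompressible Euler equations}, arXiv:2612.32830.

\bibitem{Zel} S. Zelik, \emph{Infinite energy solutions for damped Navier--Stokes equations in $\RR^2$}, J. Math. Fluid Mech. 15 (2013), 717--745.

\end{thebibliography}

\end{document}
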